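\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Multiple-source multiple-sink maximum flow in directed planar graphs in $O(n\log n)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a maximum flow from any set of sources to any set of sinks in an $n$-node directed planar graph with real capacities can be found deterministically in $O(n\log n)$ time. The previous bound was $O(n\log^3 n/(\log\log n)^2)$, and the new one matches the best known for one source and one sink. For integer capacities with sum $C$ we obtain $O(n\log(2+C/n))$. In particular, unit-capacity maximum flow and maximum bipartite matching take linear time in planar graphs.
\end{abstract}

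\section{Introduction}

Planarity has been used to speed up flow computations since the work of Ford and Fulkerson~\cite{FF}. With one source and one sink, a maximum flow in a directed planar graph can be found in $O(n)$ time if the two share a face~\cite{Hassin,HKRS} or if the capacities are all one~\cite{EK}, and in $O(n\log n)$ time in general~\cite{BK}.

Applications such as image segmentation and bipartite matching have many terminals, and joining them to a common node may destroy planarity. Miller and Naor~\cite{MN} posed the problem of handling such instances. They reduced the special case in which the net flow at every terminal is prescribed to shortest paths with negative lengths. For many sources and one sink, Klein and Mozes~\cite{KM} and, independently, Borradaile and Wulff-Nilsen~\cite{BW} obtained $O(n^{1.5}\log n)$ time. Borradaile, Klein, Mozes, Nussbaum and Wulff-Nilsen~\cite{BKMNW} then achieved $O(n\log^3 n)$ for many sources and many sinks, which Gawrychowski and Karczmarz~\cite{GK} lowered to $O(n\log^3 n/(\log\log n)^2)$. To our knowledge this is the best previous bound, even for a single sink or for unit capacities. The almost-linear algorithm for general graphs~\cite{CKL} does not improve on it.

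\paragraph{New results}

\begin{theorem}\label{thm:main}
A maximum flow from a set of sources to a set of sinks in an $n$-node directed planar graph with nonnegative real capacities can be computed in $O(n\log n)$ time.
\end{theorem}

\begin{theorem}\label{thm:int}
If the capacities are integers with sum $C$, an integral maximum flow can be computed in $O(n\log(2+C/n))$ time.
\end{theorem}

Both algorithms are deterministic. The first only adds, subtracts and compares capacities, so it is strongly polynomial. The second runs on a word RAM whose words can hold $n+C$. A terminal with limited supply or demand is modelled by a pendant arc, so the setting of~\cite{KM} is included. Pendant arcs of capacity one also give the following.

\begin{corollary}
A maximum matching in a bipartite planar graph can be computed in $O(n)$ time.
\end{corollary}

Theorem~\ref{thm:int} is optimal when the average capacity is bounded. We do not prove that Theorem~\ref{thm:main} is optimal. Any improvement to it would also improve the single-source single-sink bound of~\cite{BK}.

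The algorithm relaxes conservation at the midpoint of every edge. It then fixes the imbalances of the midpoints one at a time, greedily and irrevocably. In a suitable order, each choice can be read off a table indexed by the boundary of a disk, and the table can be updated in amortized time linear in the length of that boundary.

Repairing conservation one separator node at a time is an idea from~\cite{JV,BKMNW}. Describing planar flows by potentials is due to~\cite{Hassin,MN}, and the use of Monge boundary tables to Fakcharoenphol and Rao~\cite{FR}. Das, Probst Gutenberg and Wulff-Nilsen~\cite{DPW} represent a table entry by the last update that improved it, as we do. Najar and Zabokritskiy~\cite{NZ} recently computed planar shortest paths with negative lengths in $O(n\log n)$ time, which covers the case of prescribed net flows. They merge distance tables in quadratic time and then extend potentials top-down. Our first algorithm has the same outline, and we do not claim quadratic-time merging of distance tables as new. What we add is that the choices defining a \emph{maximum} flow can be made during the merges, and that the merges become subquadratic for small integers. We use no result of~\cite{DPW,NZ}.

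\subsection{Organization}
Section~\ref{sec:prel} fixes notation and normalizes the input. Section~\ref{sec:algo} proves Theorem~\ref{thm:main}, using a decomposition that is constructed in Section~\ref{sec:decomp}. Section~\ref{sec:int} proves Theorem~\ref{thm:int}. Section~\ref{sec:convert} recalls how to turn the resulting pseudoflow into a flow.

\section{Preliminaries}\label{sec:prel}

\subsection{Embedded Planar Graphs}\label{sec:disks}

Let $G$ be a connected plane graph with node set $V$. Let $\delta(X)$ be the set of edges with exactly one end in $X$. We call $X$ a \emph{disk} if $X$ and $V\setminus X$ are both nonempty and connected. The cuts $\delta(X)$ of disks are exactly the simple cycles of the dual. In particular, $\delta(X)$ has a clockwise cyclic order around $X$.

Suppose $X_1,X_2$ are disjoint disks and $X=X_1\cup X_2$ is a disk or is $V$. Then the cyclic orders of $\delta(X_1)$, $\delta(X_2)$ and $\delta(X)$ can be written as
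\begin{equation}\label{eq:lists}
(e_1,\dots,e_s,L_1),\qquad (L_2,e_s,\dots,e_1),\qquad (L_1,L_2),
\end{equation}
where $e_1,\dots,e_s$ are the edges between $X_1$ and $X_2$. Indeed, after contracting $X_1$, $X_2$ and $V\setminus X$, these edges are parallel, and the third node, if there is one, lies in one of the regions they bound.

A \emph{disk decomposition} is a rooted binary tree of node sets. Its root is $V$, all other sets are disks, the leaves are the singletons, and each internal set $X$ is the disjoint union of its children $X_1,X_2$. (This is a bond carving in the sense of~\cite{ST}.) We call $X=X_1\cup X_2$ a \emph{merge} of \emph{size} $|\delta(X_1)|+|\delta(X_2)|$.

\subsection{Flow}\label{sec:flow}

Each edge has two opposite darts, and each dart $d$ has a capacity $c(d)\ge0$. A \emph{pseudoflow} is an antisymmetric function $f$ on darts with $f\le c$. It is a \emph{flow} if the net inflow is zero at every node other than the sources and sinks. A path is \emph{residual} if $f(d)<c(d)$ on all its darts.

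We may assume that the input graph is simple, has at least four nodes, and has capacity zero on darts entering sources or leaving sinks. We transform it in linear time as follows.
\begin{enumerate}
\item Triangulate with edges of capacity zero.
\item Replace each node $v$ by a balanced binary tree with $\deg(v)\ge3$ leaves. The leaves take over the edges of $v$ in their cyclic order, and are joined in a cycle by edges of capacity zero. Both darts of a tree edge get the total capacity of the darts of the original edges attached below it. The root is a source or sink if $v$ was.
\item Subdivide every edge that is not incident to a root. Both halves inherit its capacities.
\end{enumerate}
Every flow in the input extends along the trees to a flow of the same value. Conversely, contracting the trees maps flows back to the input.

Roots have degree two. The new network is therefore obtained from a 2-connected plane graph $G$ of maximum degree four by placing one \emph{midpoint} $m_e$ on each edge $e$, and all terminals are midpoints. The graph has grown by a constant factor, and from now on $n=|V(G)|$. The \emph{target} $\tau_e$ is $-\infty$ if $m_e$ is a source, $+\infty$ if it is a sink, and $0$ otherwise.

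Consider a pseudoflow that is conserved at the nodes of $G$, and let $y_e$ be its net inflow at $m_e$. We call it \emph{stable} if no residual path leads from a midpoint with $y_e>\tau_e$ to a midpoint with $y_{e'}<\tau_{e'}$. By Section~\ref{sec:convert}, it suffices to find a stable pseudoflow.

\subsection{Difference Constraints}

View a constraint $\phi_j-\phi_i\le\gamma$ as an arc from $i$ to $j$ of length $\gamma$. In a feasible system, the maximum of $\phi_j-\phi_i$ is the distance $D[i,j]$. Suppose $\phi$ is given on a nonempty set $I$ of indices and satisfies $\phi_j-\phi_i\le D[i,j]$ there. By the triangle inequality,
\begin{equation}\label{eq:extend}
\phi_p=\min_{i\in I}\,(\phi_i+D[i,p])
\end{equation}
extends it to a solution of the whole system.

\subsection{Cycle Separators}\label{sec:sep}

Consider a 2-connected plane graph with $N$ nodes and nonnegative face weights, no face having more than $2/3$ of the total. A simple cycle is \emph{balanced} if each of its sides has at most $2/3$ of the weight.
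\begin{itemize}
\item (Miller~\cite{Miller}.) If the faces have bounded size, a balanced cycle of length $O(\sqrt N)$ can be found in $O(N)$ time.
\item (Gazit and Miller~\cite{GM}.) If the face sizes are $d_1,d_2,\dots$, a balanced cycle of length $O((\sum_j d_j^2)^{1/2})$ can be found in $O(N\alpha(N))$ time, hence in $O(N\log N)$ time.
\end{itemize}
The second result is needed only for Theorem~\ref{thm:int}.

\section{The Algorithm}\label{sec:algo}

The algorithm processes a disk decomposition bottom-up. At a merge it \emph{closes} the edges between the two children one by one. Closing $e$ means fixing the inflow $y_e$ permanently.

Let $X$ be the set being processed. A \emph{configuration} of $X$ assigns to each half-edge at a node of $X$ a flow, measured towards the midpoint. It must respect the capacities, be conserved at the nodes of $X$, and have sum $y_e$ on the two halves of each closed edge $e$ in $X$. The half-edges at $X$ whose edges are not closed are the \emph{legs} of $X$.

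We keep the legs in a list, numbered $a+1,\dots,b$, and call $a,\dots,b$ the \emph{positions}. A configuration with flow $x_p$ on leg $p$ has a \emph{potential} $\phi_a,\dots,\phi_b$, defined up to a constant by $\phi_p-\phi_{p-1}=x_p$. By conservation, $\beta=\phi_b-\phi_a$ is the same for all configurations. The \emph{table} of the list is
\[
D[i,j]=\max(\phi_j-\phi_i),
\]
where the maximum is over configurations. In particular $D[a,b]=\beta=-D[b,a]$. The table is \emph{exact} if every solution of the constraints $\phi_j-\phi_i\le D[i,j]$ is the potential of a configuration.

To \emph{rotate} a list of $k$ legs, extend potentials by $\phi_{i+k}=\phi_i+\beta$ and take another window of $k+1$ consecutive positions. Each new entry is an old entry plus $0$ or $\pm\beta$. To \emph{concatenate} the lists of two disjoint sets, identify the last position $h$ of the first with the first position of the second. For $i,j$ on different sides of $h$ we then have $D[i,j]=D[i,h]+D[h,j]$.

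\begin{algorithm}[ht]
\caption{StablePseudoflow}\label{alg}
\begin{algorithmic}[1]
\STATE find a disk decomposition of $G$ and the tables of the singletons
\FOR{each merge $X=X_1\cup X_2$, children first}
 \STATE rotate the lists of $X_1$ and $X_2$ into the form \eqref{eq:lists} and concatenate them
 \FOR{$e=e_1,\dots,e_s$}
  \STATE $\beta_{\rm old}:=D[a,b]$;\quad $a:=a+1$;\quad $b:=b-1$ \label{l:shrink}
  \STATE let $\beta$ be the point of $[-D[b,a],\,D[a,b]]$ nearest to $\beta_{\rm old}-\tau_e$
  \STATE close $e$ with $y_e:=\beta_{\rm old}-\beta$
  \STATE simultaneously for all $a\le i,j\le b$, replace $D[i,j]$ by \label{l:update}\\
  \quad $\min\{D[i,j],\ D[i,a]+\beta+D[b,j],\ D[i,b]-\beta+D[a,j]\}$
 \ENDFOR
\ENDFOR
\STATE undo all steps in reverse order, extending potentials by \eqref{eq:extend} \label{l:down}
\end{algorithmic}
\end{algorithm}

By \eqref{eq:lists}, when $e$ is about to be closed its two halves are the first and the last leg. Line~\ref{l:shrink} removes them from the list. The point of an interval nearest to $\pm\infty$ is the corresponding endpoint. Line~\ref{l:down} starts at the root, where one position remains, and gives it potential zero.

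\subsection{Correctness of Algorithm~\ref{alg}}

\begin{lemma}\label{lem:exact}
Before and after each closing, a configuration exists, $D$ is the table of the current list, and $D$ is exact. Among the inflows at $m_e$ that configurations attain just before $e$ is closed, $y_e$ is the one nearest to $\tau_e$.
\end{lemma}

\begin{proof}
For a singleton, the zero flow is a configuration. The configurations are defined by bounds on each $\phi_p-\phi_{p-1}$ and by $\phi_b=\phi_a$. These are difference constraints, so the table is exact. Rotation is a change of variables. Under concatenation, the configurations of the union are the pairs of configurations of the two sets, so they are described by the union of the two systems.

Now consider a closing, with $a,b$ as after Line~\ref{l:shrink}. By \eqref{eq:extend}, the restrictions of potentials to $a,\dots,b$ are precisely the solutions of the restricted table. Thus $\phi_b-\phi_a$ ranges over $[-D[b,a],D[a,b]]$. The inflow at $m_e$ is $\beta_{\rm old}-(\phi_b-\phi_a)$, which proves the claim about $y_e$.

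Closing $e$ adds the feasible constraint $\phi_b-\phi_a=\beta$. This amounts to an arc $ab$ of length $\beta$ and an arc $ba$ of length $-\beta$. A simple path uses at most one of them, so Line~\ref{l:update} computes the new distances.
\end{proof}

\begin{lemma}\label{lem:stable}
Line~\ref{l:down} produces a stable pseudoflow $f$.
\end{lemma}

\begin{proof}
A solution of the table after $e$ is closed satisfies the restricted old table, and has $\phi_b-\phi_a=\beta$. Hence \eqref{eq:extend} extends it to a solution of the old table, and the two halves of $e$ receive total flow $\beta_{\rm old}-\beta=y_e$. A solution of a concatenated table restricts to solutions for the two children. At the singletons, exactness gives the capacity and conservation constraints. So $f$ is a pseudoflow with inflow $y_e$ at each $m_e$.

Suppose $P$ is a simple residual path from $m_e$ to $m_{e'}$, where $y_e>\tau_e$ and $y_{e'}<\tau_{e'}$. Assume first that $e$ was closed before $e'$. Consider the moment just before $e$ was closed, and let $X$ be the set being processed. Let $P'$ be the prefix of $P$ that ends at the first midpoint after $m_e$ whose edge was not yet closed. Every closed edge with one end in $X$ has both ends in $X$, so $P'$ uses only half-edges at $X$.

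The restriction of $f$ to these half-edges is a configuration for that moment. Pushing a small amount along $P'$ gives another configuration, in which the inflow at $m_e$ lies strictly between $\tau_e$ and $y_e$. This contradicts Lemma~\ref{lem:exact}.

If $e'$ was closed first, the same argument applied to a suffix of $P$ raises the inflow at $m_{e'}$, again contradicting Lemma~\ref{lem:exact}.
\end{proof}

\subsection{Running Time of Algorithm~\ref{alg}}

\begin{lemma}\label{lem:monge}
If positions $(p,q,r,t)$ occur in this cyclic order, with equalities allowed, then
\[
D[p,r]+D[q,t]\ \ge\ D[p,t]+D[q,r].
\]
\end{lemma}

\begin{proof}
Walk cyclically through $p,q,r,t$. Let $J$ be the set of legs passed, and let $I\subseteq J$ be those passed between $q$ and $r$. Write $x(I)$ for the total flow on $I$. Up to constants, $\phi_r-\phi_q=x(I)$ and $\phi_t-\phi_p=x(J)$.

Choose a configuration that maximizes $x(I)+x(J)$. If it did not maximize $x(I)$, flow decomposition would give a residual path entering by a leg outside $I$ and leaving by a leg in $I$. Augmenting would increase $x(I)$ without decreasing $x(J)$. If it did not maximize $x(J)$, there would be a residual path entering outside $J$ and leaving in $J$. Augmenting would increase $x(J)$ without decreasing $x(I)$. So the configuration maximizes both, and its potential satisfies
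\[
D[p,t]+D[q,r]=(\phi_r-\phi_p)+(\phi_t-\phi_q)\le D[p,r]+D[q,t].\qedhere
\]
\end{proof}

The restricted table after Line~\ref{l:shrink} inherits this inequality.

\begin{lemma}\label{lem:merge}
A merge of size $k$, including its share of Line~\ref{l:down}, takes $O(k^2)$ time.
\end{lemma}

\begin{proof}
Rotation and concatenation take $O(k^2)$ time. We implement each closing in $O(k)$ amortized time. We describe the entries with $i\le j$. The others are handled in the same way after reversing the order of the positions and negating $\beta$, which preserves Lemma~\ref{lem:monge} and Line~\ref{l:update}.

Lemma~\ref{lem:monge} for $(a,i,j,b)$ gives
\[
D[i,b]+D[a,j]\ge D[i,j]+D[a,b]\ge D[i,j]+\beta,
\]
so the third term in Line~\ref{l:update} is redundant. The entry $(i,j)$ therefore changes exactly when
\[
\sigma(i,j):=D[i,a]+\beta+D[b,j]-D[i,j]<0 .
\]
Lemma~\ref{lem:monge} for $(i-1,i,j,a)$ and for $(b,i,j,j+1)$ gives $\sigma(i-1,j)\le\sigma(i,j)$ and $\sigma(i,j+1)\le\sigma(i,j)$. So the changed entries form a suffix of each row, and the suffix can only grow as $i$ decreases. Diagonal entries never change, because the system stays feasible.

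Store row $i$ as a stack of intervals that partition the columns $i,\dots,b$, with the rightmost on top. Label each interval with the closing that last changed it, if any. Each closing saves $\beta$ and the rows and columns $a$ and $b$ as they were before Line~\ref{l:update}. An entry can then be evaluated in constant time from its label. Hence the last entry of a row can be read or removed in constant time, and row $a$ and column $b$ can be read in $O(k)$ time. The mirror structure supplies row $b$ and column $a$. Line~\ref{l:shrink} also takes $O(k)$ time.

To execute Line~\ref{l:update}, set $j:=b$ and do the following for $i=b,b-1,\dots,a$.
\begin{enumerate}
\item Remove the columns greater than $j$ from row $i$, by popping intervals and shortening at most one. These columns changed in row $i+1$, so they change in row $i$.
\item While $\sigma(i,j)<0$, remove column $j$ from row $i$ and decrease $j$.
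\item If $j<b$, push the interval $j+1,\dots,b$ with the current label.
\end{enumerate}
The index $j$ never increases, and each row receives at most one new interval. Charging pops to pushes gives $O(k)$ amortized time.

At the end of the merge we write out the table in $O(k^2)$ time. For Line~\ref{l:down}, we save the first and last columns before each execution of Line~\ref{l:shrink}. Then \eqref{eq:extend} takes $O(k)$ time per closing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:decomp} below with unit costs and $\ell=\lceil\log_4 n\rceil$. It takes $O(n\log n)$ time. By Lemma~\ref{lem:merge}, the merges of scale $i$ take $O(n/4^i)\cdot O(4^i)=O(n)$ time, and there are $O(\log n)$ scales. Lemmas~\ref{lem:stable} and~\ref{lem:convert} complete the proof.
\end{proof}

\section{Constructing a disk decomposition}\label{sec:decomp}

The costs and part (b) of the next lemma serve only Theorem~\ref{thm:int}. For Theorem~\ref{thm:main}, all clusters below are single nodes, $\Delta_i=1$, and $W_i$ is a constant.

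\begin{lemma}\label{lem:decomp}
Let $\ell\ge0$ be an integer, and let the edges of $G$ have integer costs $\lambda(e)\ge1$ with $\sum_e\lambda(e)^2=O(n)$. In $O(n(\ell+1))$ time one can find a disk decomposition and give each merge a \emph{scale} $i\in\{0,\dots,\lceil\log_4n\rceil\}$ so that:
\begin{enumerate}
\item[(a)] for $i\le\ell$ there are $O(n/4^i)$ merges of scale $i$, each of size $O(2^i)$;
\item[(b)] for $i>\ell$ there are $O(W_in/4^i)$ merges of scale $i$, each with $\lambda(\delta(X_1))+\lambda(\delta(X_2))=O(W_i2^i)$, where $W_i=O(2^{(i-\ell)/60})$.
\end{enumerate}
\end{lemma}

We first split $G$ recursively into connected sets whose complements have few components. We then rearrange the splits into merges of disks.

\subsection{Splitting into Connected Pieces}

\paragraph{Clusters.}
We use a hierarchy in the manner of Frederickson~\cite{Fred}. Start with a spanning tree of $G$, and repeatedly contract a maximal matching among the tree edges that have an end of degree at most two. Degrees remain at most four. A tree with $N\ge2$ nodes has at least $N/4$ such edges, each adjacent to at most four others, so the matching has at least $N/20$ edges.

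After $j\le\log_2 n$ rounds we have at most $(19/20)^jn$ connected \emph{clusters of level $j$}, each with at most $2^j$ nodes. Let $\Gamma_j$ be the simple planar graph of adjacencies between them. Each edge of $\Gamma_j$ stores the list and the total cost of the edges of $G$ it represents. Concatenating lists, we build $\Gamma_{j+1}$ in time linear in the size of $\Gamma_j$, so all levels take $O(n)$ time. We number $V$ so that each cluster is an interval.

At scale $i$ we use the clusters of level $j_i$, where
\[
j_i=\lfloor\max(0,i-\ell)/240\rfloor,\qquad \Delta_i=2^{j_i},\qquad W_i=\kappa\Delta_i^4,
\]
and $\kappa$ is a large constant. We use the costs $\lambda_i=\lambda$ for $i>\ell$, and $\lambda_i\equiv1$ for $i\le\ell$.

\paragraph{Pieces and weights.}
A \emph{piece} is a connected node set $P$. Its \emph{holes} are the components of $G-P$. Each hole is assigned to one adjacent node of $P$. A \emph{split} divides $P$ into two pieces $P_1,P_2$. The holes of $P_1$ are the holes of $P$ adjacent only to $P_1$, which keep their assigned nodes, and one new hole containing $P_2$. We say that the split \emph{creates} this hole. The same holds for $P_2$.

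At scale $i$, let $M(P)=\sum_{v\in P}\sum_{e\ni v}\lambda_i(e)^2$. The \emph{weight} of $P$ is
\[
w(P)=4^{-i}M(P)+2^{-i}\lambda_i(\delta(P))+(\text{number of holes of }P).
\]
Each of the three terms is a sum of contributions of nodes of $P$, and this defines weights on those nodes.

\begin{lemma}\label{lem:divide}
Let $P$ be a piece that is a union of clusters of level $j_i$, and write $\Delta=\Delta_i$. With $O(\Delta)$ splits, cutting edges of total cost $O(\Delta^2\sqrt{M(P)})$, one can divide $P$ into parts such that each part is either a single node or a union of clusters carrying at most $2/3$ of the node weights of $P$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the subgraph of $\Gamma_{j_i}$ induced by $P$, and let $w=w(P)$. At most $4\Delta$ edges of $G$ touch a cluster $K$. By Cauchy--Schwarz, their total cost is at most $\sqrt{4\Delta M(K)}$.

Suppose that for some cluster $K$ every component of $\Gamma-K$ weighs at most $w/2$. Split off these components one at a time. Then break $K$ into single nodes by removing leaves of a spanning tree. Only edges touching $K$ are cut, so the claim holds.

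Otherwise each $\Gamma-K$ has a component of weight more than $w/2$. Consider the incidence tree of the clusters and the blocks of $\Gamma$. At each cluster, orient the edge that leads to its heavy component outwards, and the other edges inwards. A sink of this tree is a block $B$. Add to the weight of each cluster of $B$ the weight of everything that hangs from it outside $B$. These weights sum to $w$ and each is less than $w/2$. So $B$ has at least three clusters and is 2-connected.

A balanced cycle in the dual of $B$ divides $B$ into two connected sets. Together with the hanging parts, these give a balanced split of $P$. If $i\le\ell$, subdivide each dual edge once and use Miller's theorem. The faces have size at most eight, so the cost is $O(\sqrt{|P|})$.

If $i>\ell$, replace each dual edge of cost $\Lambda$ by a path of $1+\lceil\Lambda/\Delta\rceil$ edges. The face of $K$ then has size at most $8\Delta+\sqrt{4\Delta M(K)}/\Delta=O(\Delta\sqrt{M(K)})$. The theorem of Gazit and Miller gives a cycle of length $O(\Delta\sqrt{M(P)})$. The cost of the cut is at most $\Delta$ times this length.
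\end{proof}

\begin{lemma}\label{lem:splits}
In $O(n(\ell+1))$ time one can split $V$ recursively into single nodes, and give each split a scale, so that there are $O(n/4^i)$ splits of scale $i$ and the three pieces in each of them have weight $O(W_i)$ at that scale.
\end{lemma}

\begin{proof}
We run phases $i=\lceil\log_4n\rceil,\dots,0$, discarding single nodes as they appear. Phase $i$ consists of rounds. In each round we apply Lemma~\ref{lem:divide} to every piece of weight more than $W_i$. The remaining pieces are always unions of current clusters, since $j_i$ does not increase from one phase to the next.

Dividing a piece of weight $w>W_i$ creates $O(\Delta_i)$ holes and cuts edges of cost $O(\Delta_i^22^i\sqrt w)$. It therefore adds weight $O(\Delta_i^2\sqrt w)\le\eta w$, where $\eta=O(\kappa^{-1/2})$. Choose $\kappa$ so that $(1+\eta)^{15}\le3/2$ and so that the initial piece $V$, whose weight is $O(1)$, weighs at most $\kappa$. Each part that is kept weighs at most $(2/3+\eta)w\le3w/4$.

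At the start of a later phase $i$, each piece weighs at most $4W_{i+1}\le64W_i$. So 15 rounds suffice, and all pieces arising in the phase have weight $O(W_i)$.

Let $\Phi_i$ be the largest total weight during phase $i$. In passing from scale $i+1$ to scale $i$, the second and third terms of the weights at most double. The first terms sum to $O(n/4^i)$. Hence
\[
\Phi_i\le\tfrac32\bigl(O(n/4^i)+2\Phi_{i+1}\bigr)=O(n/4^i)+3\Phi_{i+1},
\]
which gives $\Phi_i=O(n/4^i)$. Phase $i$ makes $O(\Phi_i/W_i)$ divisions, and so $O(n/4^i)$ splits. After phase $0$ the pieces have bounded size. We break them into single nodes and give these splits scale $0$.

It remains to bound the time. A phase $i\le\ell$ takes $O(n)$ time. For $i>\ell$, each cluster stores $M(K)$, and each piece stores its clusters and its boundary edges. Each boundary edge is labelled with its hole and the cluster of its inner end. Maintaining the boundary data takes $O(W_i2^i)$ time per split and $O(2^i\Phi_i)$ time per round, so $O(W_in/2^i)$ in the phase.

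The graphs used in Lemma~\ref{lem:divide} during one round have total size $O((19/20)^{j_i}n+n/\Delta_i)$. Each has size $O(W_i4^i)=2^{O(i)}$, so they are processed in $O(i\,(19/20)^{j_i}n)$ time. Summing both bounds over $i>\ell$ gives $O(n(\ell+1))$.
\end{proof}

\subsection{From Pieces to Disks}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Take the splits of Lemma~\ref{lem:splits}. A split $P=P_1\cup P_2$ defines a partition of $V$ into parts
\[
\widehat P_1,\ \widehat P_2,\ H_1,\dots,H_t .
\]
Here $H_1,\dots,H_t$ are the \emph{shared} holes, that is, the holes of $P$ adjacent to both $P_1$ and $P_2$. The part $\widehat P_1$ consists of $P_1$ and the holes adjacent only to $P_1$, and $\widehat P_2$ is defined likewise. All parts are connected, $\widehat P_1$ and $\widehat P_2$ are adjacent, and each shared hole is adjacent to both. The split creates the holes $V\setminus\widehat P_1$ and $V\setminus\widehat P_2$.

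Once created, a hole passes from piece to child until it is shared at some split or becomes a hole of a single node $v$. In the second case it equals $V\setminus\{v\}$, since $G$ is 2-connected. Thus each part $Z$ with $|Z|>1$ has a \emph{partner} split in which $V\setminus Z$ is a part. If $Z$ is a shared hole, the partner is the split that created it. If $Z$ is $\widehat P_1$ or $\widehat P_2$, the partner is the split at which $V\setminus Z$ is shared.

We now define a recursive procedure. It receives a set $Y$ and a split in which $V\setminus Y$ is a part, and it builds a tree with root $Y$. It first builds each part $Z\subseteq Y$ with $|Z|>1$ recursively, using the partner of $Z$. By symmetry assume $\widehat P_1\subseteq Y$. Starting with $\widehat P_1$, it merges in the shared holes contained in $Y$ one at a time, and finally $\widehat P_2$ if $\widehat P_2\subseteq Y$. By the adjacencies noted above, all sets in these $t$ merges are disks.

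We call the procedure on $V\setminus\{v\}$, for an arbitrary $v$, with the split that created this hole. We then merge the result with $\{v\}$ and give this last merge scale $0$.

If $t\ge1$, the recursive calls are on proper subsets of $Y$. If $t=0$, there is just one recursive call, and its split has a shared hole. So the recursion terminates.

No split with $t\ge1$ is used by two calls. The sets of two such calls would be complements of parts in a partition with at least three parts, so they would intersect. One call would then be a descendant of the other, and its set a proper subset of the other's. This is impossible for complements of parts of one partition.

Give the merges of a call the scale $i$ of its split. There are $t=O(W_i)$ of them. Every edge between two parts lies in $\delta(P_1)\cup\delta(P_2)$, whose $\lambda_i$-cost is $O(W_i2^i)$. Since $W_i=\kappa$ for $i\le\ell$, this proves (a) and (b). The lists \eqref{eq:lists} are computed bottom-up in time linear in the sizes of the merges, which sum to $O(\sum_iW_i^2n/2^i)=O(n)$.
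\end{proof}

\section{Small integer capacities}\label{sec:int}

With integer capacities, all table entries and potentials in Algorithm~\ref{alg} are integers. We run the same algorithm, but store the tables of large merges by their mixed differences, as is done for unit-Monge matrices~\cite{Tiskin}. The update rule in Lemma~\ref{lem:unit} resembles Oh's rule for contracting a positroid~\cite{Oh}.

\subsection{Chords}

Let $u_e$ be the maximum of $1$ and the capacities on the two halves of $e$. For a leg $p$ on $e$, put $u_p=u_e$. For legs $p\ne q$, draw
\[
D[p-1,q-1]+D[p,q]-D[p-1,q]-D[p,q-1]
\]
\emph{chords} with tail $p$ and head $q$. This number is nonnegative by Lemma~\ref{lem:monge}. The chords are \emph{forward} if $p<q$ and \emph{backward} if $p>q$. Also draw $u_p-D[p-1,p]$ forward chords and $u_p-D[p,p-1]$ backward chords from $p$ to itself.

For $i\le j$, let $F(i,j)$ and $F'(i,j)$ count the forward and the backward chords with both ends in $\{i+1,\dots,j\}$. Let $u(i,j)=u_{i+1}+\dots+u_j$. Induction on $j-i$ gives
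\begin{equation}\label{eq:chords}
D[i,j]=u(i,j)-F(i,j),\qquad D[j,i]=u(i,j)-F'(i,j),
\end{equation}
and these equations determine the chords. Rotation leaves the chords unchanged, apart from renumbering, because the shifts by $\beta$ cancel in their definition. Concatenation takes the union of the two families of chords. Line~\ref{l:shrink} deletes the chords that touch the two end legs.

Let $\alpha(p)$ be $2u_p$ minus the number of chords with tail $p$, and let $\omega(p)$ be $2u_p$ minus the number with head $p$. We say that $p$ has $\alpha(p)$ \emph{tail vacancies} and $\omega(p)$ \emph{head vacancies}. From \eqref{eq:chords},
\begin{equation}\label{eq:vac}
\begin{aligned}
D[i,a]+D[a,b]-D[i,b]&=\textstyle\sum_{p\le i}\alpha(p),\\
D[a,b]+D[b,j]-D[a,j]&=\textstyle\sum_{q>j}\omega(q).
\end{aligned}
\end{equation}
In particular, there are $D[a,b]+D[b,a]$ vacancies of each kind. Between closings $\phi_b-\phi_a$ is constant, so the left sides of \eqref{eq:vac} vanish. Every leg $p$ is then the tail of exactly $2u_p$ chords and the head of exactly $2u_p$. Hence Line~\ref{l:shrink} creates at most $4u_e$ vacancies of each kind, at the surviving ends of the deleted chords.

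Let the \emph{bucket} $A_p$ be the multiset of heads of the forward chords with tail $p$. To \emph{send} a value through a bucket, insert it and remove a largest element. The removed element travels on to the next bucket.

\begin{lemma}\label{lem:unit}
Suppose the distance matrix $D$ satisfies \eqref{eq:chords}, that $\alpha,\omega\ge0$, and that $D[a,b]+D[b,a]\ge1$. Let $p^*$ be the first leg with a tail vacancy and $q^*$ the last leg with a head vacancy. Adding the constraint $\phi_b-\phi_a\le D[a,b]-1$ changes the chords as follows: insert $\infty$ into $A_{p^*}$, and send $q^*$ through $A_{a+1},\dots,A_b$. This fills one tail vacancy at $p^*$ and one head vacancy at $q^*$, and leaves the other vacancies as they were.
\end{lemma}

\begin{proof}
The system stays feasible. The entry $D[i,j]$ drops by one if the nonnegative integer
\[
S(i,j)=D[i,a]+D[a,b]+D[b,j]-D[i,j]
\]
is zero, and otherwise it is unchanged.

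For $i\ge j$, \eqref{eq:chords} shows that $S(i,j)$ equals $D[a,b]+D[b,a]$ plus the number of backward chords with head at most $j$ and tail greater than $i$. So these entries are unchanged.

For $i\le j$, \eqref{eq:chords} and \eqref{eq:vac} give
\[
S(i,j)=\sum_{p\le i}\alpha(p)+\sum_{q>j}\omega(q)
+\#\{\text{forward chords with tail}\le i\text{ and head}>j\}.
\]
For $a\le i<p^*$, let $z_i$ be the maximum of $q^*$ and the elements of $A_{a+1},\dots,A_i$. Then $D[i,j]$ drops exactly when $i<p^*$ and $j\ge z_i$. Since the diagonal does not drop, $z_i>i$.

In the stated operation, each bucket $p<p^*$ gains $z_{p-1}$ and loses $z_p$. Bucket $p^*$ gains $z_{p^*-1}$ and passes on $\infty$, so later buckets are unaffected. The new chords are forward, because $z_{p-1}\ge p$. For $i\ge p^*$ the count $F(i,j)$ is unchanged. For $i<p^*$ its change telescopes to $1$ if $z_i\le j$, and to $0$ otherwise. So \eqref{eq:chords} holds for the new matrix. Finally, the multiset of tails gains just $p^*$, and the multiset of heads gains just $z_a=q^*$.
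\end{proof}

Line~\ref{l:update} consists of $m=D[a,b]-\beta$ applications of Lemma~\ref{lem:unit}, followed by $D[b,a]+\beta$ applications of its mirror image to the backward chords.

The $m$ applications can be batched. Insert $\infty$ for each of the first $m$ tail vacancies, and then send the last $m$ head vacancies through the buckets. Inserting the copies of $\infty$ early is harmless, since a pass changes nothing after it picks up its first $\infty$. Moreover, when a multiset $Q$ is sent through $A_p$ in any order, the bucket keeps the $|A_p|$ smallest elements of $A_p\cup Q$ and passes on the rest.

\subsection{Running Time}

The next proof uses two known devices. One is the merging of binary tries (cf.~\cite{Karcz}). The other is the lazy treatment of blocks from the solution of the contest problem \emph{Sushi} (JOI Spring Camp, 2016).

\begin{lemma}\label{lem:fast}
If tables are given as lists of chords with multiplicities, a merge of size $k$, including its share of Line~\ref{l:down}, takes
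\[
O\Bigl(\log k\sum_{p=1}^k\min\{k,\,u_p\sqrt k\}\Bigr)
\]
time.
\end{lemma}

\begin{proof}
We describe the forward chords; the backward chords are kept in a mirror structure. By \eqref{eq:chords}, the total counts give $D[a,b]$ and $D[b,a]$.

Store each multiset in a binary trie over $\{1,\dots,k,\infty\}$, where a trie node holds the total multiplicity below it. Changing a multiplicity, or splitting off a given number of largest elements, takes $O(\log k)$ time and creates $O(\log k)$ trie nodes. Two tries are united by recursing on their common nodes, in time $O(1)$ plus a constant per node destroyed. So an entire multiset can be sent through a bucket in $O(\log k)$ amortized time. Consequently any closing can be carried out directly in $O(k\log k)$ amortized time. Leg $p$ is the tail of $O(\min\{k,u_p\})$ distinct chords, so building the tries and listing them at the end fit in the bound.

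To speed up closings with $u_e\le\sqrt k$, group the buckets into $O(\sqrt k)$ blocks of at most $\lceil\sqrt k\rceil$ consecutive buckets. Sending a value through a block inserts it into the union of the block's buckets and emits the maximum of that union. We record the value in a \emph{pending} multiset and leave the buckets untouched.

To find the emitted value, the block keeps a heap. It holds the pending values not yet emitted and, for each bucket, a cursor to its largest element not yet emitted. Sending a value through the block then takes $O(\log k)$ time. To \emph{flush} the block, send its pending multiset through its buckets, discard the output, and rebuild the heap. This takes $O(\sqrt k\log k)$ amortized time. We flush a block before accessing its buckets directly, and rebuild its heap afterwards.

If $u_e>\sqrt k$, flush all blocks and close $e$ directly. Now let $u_e\le\sqrt k$. A forward chord that must be deleted has its tail at the first leg or its head at the last leg. Those of the first kind are in one bucket. Those of the second kind have the largest value in use. They lie in at most $2u_e$ blocks, which we recognize by their maxima. So the deletions and the insertions of $\infty$ need $O(u_e)$ flushes. After that, $O(u_e)$ values are sent through all blocks. The total is $O(u_e\sqrt k\log k)$.

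To undo a closing whose old list had positions $a,\dots,b$, Line~\ref{l:down} needs $\phi_b=\phi_a+\beta_{\rm old}$ and
\[
\phi_a=\min_{a<i<b}\bigl(\phi_i+u(a,i)-\#\{\text{backward chords with tail}\le i\}\bigr).
\]
A closing changes the number of backward chords with a given tail at $O(\min\{k,u_e\})$ legs. These changes are known from the deletions and the vacancies, and we record them. While undoing the merge, we keep the values $\phi_i+u(0,i)-\#\{\text{backward chords with tail}\le i\}$ in a segment tree. It supports addition on a suffix, activation of a position when $\phi_i$ becomes known, and the minimum over active positions. Each operation takes $O(\log k)$ time, which fits in the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Put $U=2+\lceil C/n\rceil$, $\ell=\lceil\frac52\log_2U\rceil$ and $\lambda(e)=\lceil(u_e/U)^{1/4}\rceil$.

We first check that $\sum_e\lambda(e)^2=O(n)$. In the trees of Section~\ref{sec:flow}, there are $O(n/2^h)$ edges whose lower end has height $h$. Their capacities sum to at most $2C$, because the subtrees below them are disjoint. By Cauchy--Schwarz they contribute $O(n2^{-h/2})$ to $\sum_e\sqrt{u_e/U}$. The non-tree edges contribute $O(n)$ in the same way. So Lemma~\ref{lem:decomp} applies, and it takes $O(n\log U)$ time.

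Use Lemma~\ref{lem:merge} for the merges of scale at most $\ell$. They take $O(n\log U)$ time in total. Use Lemma~\ref{lem:fast} for the others. A table on $k$ legs can be converted between the two representations in $O(k^2)$ time. We charge this to the merge of scale at most $\ell$, or the singleton, that produces or consumes the explicit table.

Consider a merge of scale $i>\ell$ and size $k$. Its legs have total cost $L$, where $k\le L=O(W_i2^i)$. We have
\[
\min\{k,u_e\sqrt k\}\le k^{3/4}(u_e\sqrt k)^{1/4}\le k^{7/8}U^{1/4}\lambda(e),
\]
so the merge takes $O(U^{1/4}L^{15/8}\log L)=O(U^{1/4}L^{1.9})$ time. Since $U^{1/4}\le2^{\ell/10}$ and $W_i^{2.9}=O(2^{(i-\ell)/20})$, all merges of scale $i$ together take
\[
O\bigl(W_i\,n\,4^{-i}\cdot U^{1/4}(W_i2^i)^{1.9}\bigr)=O\bigl(n\,2^{-(i-\ell)/20}\bigr)
\]
time. The sum over $i>\ell$ is $O(n)$. The resulting stable pseudoflow is integral, and Lemma~\ref{lem:convert} completes the proof.
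\end{proof}

\section{Converting a stable pseudoflow into a maximum flow}\label{sec:convert}

This step is known~\cite{JV,KM,BKMNW}, and we recall the argument for the reader's convenience.

\begin{lemma}[\cite{BKMNW}]\label{lem:convert}
A stable pseudoflow can be converted into a maximum flow in $O(n)$ time. The conversion preserves integrality.
\end{lemma}

\begin{proof}
Let $R$ be the set of nodes reachable by residual paths from the sources and from the nonterminals with positive inflow. By stability, $R$ contains no sink and no nonterminal with negative inflow. Every dart leaving $R$ is saturated.

The method of Kaplan and Nussbaum~\cite{KN}, with the shortest-path algorithm of~\cite{HKRS}, finds in linear time a pseudoflow with the same inflows whose positive darts form an acyclic graph. It preserves integrality. The net flow out of $R$ is unchanged, so the darts leaving $R$ are still saturated. In particular, no positive dart enters $R$.

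Visit the nonterminals in $R$ in reverse topological order. At each, reduce incoming flow until the net inflow is zero. Then visit the nonterminals outside $R$ in topological order, and reduce outgoing flow in the same way. No dart between $R$ and its complement changes. The result is a flow that saturates a cut separating the sources from the sinks, so it is maximum.
\end{proof}

\end{document}
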